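# Privately Learning Halfspaces with Nearly Linear Sample Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that halfspaces over the grid $\{-X,\dots,X\}^d$ can be properly learned with approximate differential privacy from $\widetilde O(d\log\log X/(\alpha\varepsilon))$ examples. No assumption is made on the margin or the distribution. The best previous bounds were of order $d^{2.5}\log^*X$, or $d^2$ times a power of $\log X$. Our bound is optimal in $d$, $\alpha$ and $\varepsilon$ up to logarithmic factors, which settles the dependence on the dimension. We also obtain nearly linear bounds for private linear feasibility and for privately finding a point in a convex hull. The method carries the trimming idea of Manurangsi and Suksompong from private fair division to hyperplane arrangements.

## 1. Introduction

An algorithm $\mathcal A$ is $(\varepsilon,\delta)$-differentially private (DP) if $\Pr[\mathcal A(S)\in E]\le e^\varepsilon\Pr[\mathcal A(S')\in E]+\delta$ for every event $E$ and all datasets $S,S'$ of size $n$ that differ in one record. Throughout, $\varepsilon\in(0,1]$, $\alpha,\beta,\delta\in(0,\frac12]$, and $[\pm X]=\{-X,\dots,X\}$ for an integer $X\ge1$.

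Without privacy, $\Theta(d)$ examples are necessary and sufficient to learn halfspaces over $[\pm X]^d$ to constant accuracy. It has been open whether privacy forces a higher power of $d$.

### Previous results

The table suppresses accuracy and privacy parameters.

| Source | Sample complexity |
|---|---|
| Kasiviswanathan et al. [15] (tight for $\delta=0$ [11]) | $O(d^2\log 2X)$ |
| Beimel, Moran, Nissim, Stemmer [2] | $\widetilde O(d^{4.5})\,2^{O(\log^*X)}$ |
| Kaplan, Mansour, Stemmer, Tsfadia [13] | $\widetilde O(d^{2.5})\,2^{O(\log^*X)}$ |
| Nissim, Tsfadia, Yan [20] | $\widetilde O(d^{5.5}\log^*X)$ |
| Karni, Tsfadia [14] | $\widetilde O(\min\{d^{2.5}\log^*X,\ d^{2.5}+d^{1.5}2^{\log^*X}\})$ |
| Lower bound for small $\delta$: proper [5], improper [10] | $\Omega(d\log^*X)$ |

The gap in $d$ is posed as an open problem in [13, 14, 10]. A nearly linear bound was claimed by Huang, Chen and Tsai, but their algorithm is not private [20, Appendix C].

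Two other recent results also stop at $d^2$, even for $X=1$. Moran and Yan [19] give a bound nearly linear in the Littlestone dimension, which here is $\Theta(d^2\log 2X)$. Chu and Zhang [6] give a polynomial-time solver for linear programs with relative slack $\eta$ that violates $\widetilde O(d^{1.5}\sqrt{\log(1/\eta)})$ constraints. On the grid, $\eta$ must be exponentially small in $d$.

For finding a point in the convex hull of the input, [2] and [20] give $\widetilde O(d^{2.5})2^{O(\log^*X)}$ and $\widetilde O(d^{5.5}\log^*X)$ by computing center points; see also [1]. Linear dependence on $d$ is necessary for this problem and for linear feasibility [12].

### New results

**Theorem A (halfspaces).** Let $H=\log\frac{d}{\alpha\beta\varepsilon\delta}+\log\log(16X)$. Halfspaces over $[\pm X]^d$ have a proper $(\varepsilon,\delta)$-DP realizable PAC learner, with error $\alpha$ and failure probability $\beta$, that uses
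$$O\Big(\frac{dH}{\alpha\varepsilon}\,\log^4(2d)\,\log\frac{dH}{\alpha\varepsilon}\Big)$$
examples. Agnostic learning needs only $O((d+\log(1/\beta))/\alpha^2)$ more.

For inputs of size $n$, put
$$\Delta=\frac{d\log^4(2d)\log(2n)}{\varepsilon}\Big(\log\frac{nd}{\beta\delta}+\log\log(16X)\Big).$$

**Theorem B (linear constraints).** There is an $(\varepsilon,\delta)$-DP algorithm whose input is $n$ constraints $\langle a,x\rangle\ge b$ with $a\in[\pm X]^d\setminus\{0\}$ and $b\in[\pm X]$, not necessarily feasible. With probability at least $1-\beta$ its output violates at most $\mathrm{OPT}+O(\Delta)$ of them. Here $\mathrm{OPT}$ is the least number violated by a point of $\mathbb R^d$.

**Theorem C (convex hull).** There is an absolute constant $C$ and an $(\varepsilon,\delta)$-DP algorithm that, given $n\ge C\Delta\log\frac{nd}{\beta\delta}$ points of $[\pm X]^d$, outputs a point in their convex hull with probability at least $1-\beta$.

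Theorem A improves the previous bounds for large $d$ unless $X$ is doubly exponential in roughly $d^{1.5}$. We do not close the gap between $\log^*X$ and $\log\log X$. As with the bounds in the table, we do not claim polynomial running time.

### The idea

In private fair division [17], utilities have unknown scale, so small additive noise in utility guarantees nothing. Manurangsi and Suksompong *trim* the most valuable items and apply an existence theorem to the trimmed instance. This gives a candidate whose quality depends on no single item. The exponential mechanism [18], with a score counted in items, then finds such a candidate.

For halfspaces, margins have an unknown scale in every direction. We run the exponential mechanism with a data-dependent base measure that adapts to these scales. This reduces the effective number of candidates from $e^{\Theta(d^2\log 2X)}$ to $e^{\widetilde O(d)}$. However, the base measure can reveal a record whose hyperplane is unusually close to the output.

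We therefore penalize influential records. To analyze the penalty at a point, we trim the largest influences there and solve the trimmed instance. The solution gives an ellipsoid of alternative points. Inside it, the points where no record is influential carry almost all of the probability.

We measure influence by Lewis weights [16, 8] with a very small exponent. Capping such weights is related to the leverage-score reweighting of [7]. Averaging over slowly varying ellipsoids is familiar from the Dikin walk [9]. Theorem C also uses Gaussian noise shaped by a stable data-dependent matrix, as in [4]. We prove all the facts about these tools that we need.

## 2. Trimmed Lewis weights

For $N\succ0$ write $\|a\|_N=(a^\top Na)^{1/2}$. We often use that $N^{-1}\succeq aa^\top$ if and only if $\|a\|_N\le1$.

Fix finitely many nonzero vectors $a_j\in\mathbb R^d$ and parameters $\rho>0$, $\gamma\in(0,1]$. For a vector $s$ of positive numbers $s_j$ and a *cap* $k\in[1,\infty]$, define
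$$\Psi_{k,s}(N)=I+\rho\sum_j\min\Big\{k,\Big(\frac{\|a_j\|_N}{s_j}\Big)^\gamma\Big\}\frac{a_ja_j^\top}{\|a_j\|_N^2}.$$

**Lemma 1 (comparison).** There is a unique $M=M_k(s)\succ0$ with $\Psi_{k,s}(M)=M^{-1}$, and it is continuous in $s$. If $\Psi_{k,s}(N)\succeq N^{-1}$ then $M\preceq N$. If $\Psi_{k,s}(N)\preceq N^{-1}$ then $N\preceq M$.

*Proof.* Write $\Psi=\Psi_{k,s}$. Let $g(x)=x$ for $x\le k$ and $g(x)=k+k\log(x/k)$ for $x>k$. The function
$$\tfrac12\operatorname{tr}N-\tfrac12\log\det N+\frac\rho\gamma\sum_j g\big((\|a_j\|_N/s_j)^\gamma\big)$$
is coercive on the positive definite cone, uniformly in $s$. Its gradient is $\frac12(\Psi(N)-N^{-1})$, so any minimizer solves the equation.

The map $\Psi$ reverses the order $\preceq$, and $\Psi(cN)\succ c^{-1}\Psi(N)$ for $c>1$. Suppose $\Psi(N_1)\preceq N_1^{-1}$ and $\Psi(N_2)\succeq N_2^{-1}$. Let $c$ be minimal with $N_1\preceq cN_2$. If $c>1$, then
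$$N_1^{-1}\succeq\Psi(N_1)\succeq\Psi(cN_2)\succ c^{-1}\Psi(N_2)\succeq(cN_2)^{-1},$$
contradicting minimality. Hence $N_1\preceq N_2$. This gives both comparisons and uniqueness. Continuity follows because the minimizer is unique. ∎

Define the *trimmed weights* $t_j^k(s)=\min\{k,(\|a_j\|_{M_k(s)}/s_j)^\gamma\}$ and the *weights* $t_j=t_j^\infty$. With $M=M_k(s)$ and the unit vectors $e_j=M^{1/2}a_j/\|a_j\|_M$, the defining equation gives
$$M+\rho\sum_jt_j^k\,e_je_j^\top=I,\qquad \operatorname{tr}M+\rho\sum_jt_j^k=d.\tag{1}$$
In particular, $M\preceq I$ and $\sum_jt_j^k\le d/\rho$. Put
$$J(N,s)=\tfrac12\operatorname{tr}N-\tfrac12\log\det N+\frac\rho\gamma\sum_j\Big(\frac{\|a_j\|_N}{s_j}\Big)^\gamma,\qquad F(s)=\min_{N\succ0}J(N,s)=J(M_\infty(s),s).$$

**Lemma 2.** $F(s')\ge F(s)+\rho\sum_jt_j(s)\log(s_j/s_j')$.

*Proof.* Let $M=M_\infty(s)$. For any $N\succ0$, set $D=M^{-1/2}NM^{-1/2}$. The inequality $x-t\ge t\log(x/t)$ gives
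$$J(N,s')-J(M,s)\ge\tfrac12\operatorname{tr}(M(D-I))-\tfrac12\log\det D+\frac\rho2\sum_jt_j\log(e_j^\top De_j)+\rho\sum_jt_j\log\frac{s_j}{s_j'}.$$
We have $D-I\succeq\log D$, and $\log(e_j^\top De_j)\ge e_j^\top(\log D)e_j$ by Jensen's inequality. By (1), the first three terms therefore have a nonnegative sum. ∎

Define
$$P=\sum_jt_j^2,\qquad E_h=\sum_j(t_j-h)_+,\qquad G_k=\sum_j(t_j-k)_+^2.$$

**Lemma 3 (trimming).** For every $s$, finite $k$ and $0\le h\le k$,
$$M_\infty\preceq M_k,\qquad \sum_j(t_j^k-h)_+\le E_h,\qquad P\ge\sum_j(t_j^k)^2+G_k.$$

*Proof.* The first claim follows from Lemma 1, since $\Psi_{\infty,s}\succeq\Psi_{k,s}$. It implies $\min\{k,t_j\}\le t_j^k\le k$. By (1) it also implies $\sum t_j^k\le\sum t_j$. The second claim now follows from $(x-h)_+=x-\min\{x,h\}$. For the third, write
$$P-\sum_j(t_j^k)^2=\sum_j\big[(t_j-k)^2-(t_j^k-k)^2\big]+2k\sum_j(t_j-t_j^k).$$
The last sum is nonnegative. The bracket equals $(t_j-k)^2$ if $t_j>k$ and is nonnegative otherwise. ∎

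Let $\mathbb B$ be the Euclidean unit ball in $\mathbb R^d$, and let $\omega_d$ be its volume.

**Lemma 4.** Let $u$ be uniform in $\mathbb B$. Let $y_j(u)$ be at most $n$ affine functions with nonzero gradients $c_j$.

(a) $\Pr[|y_j(u)|\le r\|c_j\|]\le dr$ for all $r>0$.

(b) Suppose $U\ge1$ and all $\|c_j\|\le U$. Put $\Lambda=2+2\log U$ and $s_j=\max\{1,|y_j(u)|\}$. Then for all $r>0$,
$$\mathbb E\det\Big(I+r^2\sum_j\frac{c_jc_j^\top}{s_j^2}\Big)^{1/2}\le\sum_{i=0}^d\binom ni(rd\Lambda)^i.$$

*Proof.* Inscribing a double cone in a ball shows $\omega_{i-1}/\omega_i\le i/2$. So the projection of $u$ onto an $i$-dimensional subspace has density at most $\omega_{d-i}/\omega_d\le(d/2)^i$. This gives (a).

For a set $T$ of indices, let $V_T$ be the square root of the Gram determinant of $(c_j)_{j\in T}$. By Cauchy–Binet and subadditivity of the square root, the random variable in (b) is at most
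$$\sum_{|T|\le d}r^{|T|}\,V_T\prod_{j\in T}s_j^{-1}.$$
If $V_T>0$, the vector $(y_j)_{j\in T}$ has density at most $d^{|T|}/V_T$. It is supported in a product of intervals of length $2U$. The integral of $1/\max\{1,|y|\}$ over such an interval is at most $\Lambda$. So the term for $T$ has expectation at most $(rd\Lambda)^{|T|}$. ∎

## 3. The mechanism

Fix $n$, a bound $U\ge1$, and a 1-Lipschitz loss $\ell:\mathbb R\to[0,1]$ that is constant on $(-\infty,-1]$ and on $[1,\infty)$. A *record* is a pair $(a,b)\in\mathbb R^d\times\mathbb R$ with $0<\|a\|\le U$. For a dataset $S$ of at most $n$ records and $w\in\mathbb R^d$, put
$$y_j(w)=\langle a_j,w\rangle-b_j,\qquad s_j(w)=\max\{1,|y_j(w)|\},\qquad \ell_S(w)=\sum_j\ell(y_j(w)).$$
We write $M_k(w)$, $t_j(w)$, $F(w)$ and so on for the quantities of Section 2 evaluated at $s(w)$. The public parameters are
$$K=2\lceil\log_2 8d\rceil,\quad \Lambda=2+2\log U,\quad \xi=\frac1{200ndK^2},\quad \zeta=\frac{\xi}{nd\Lambda},$$
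$$L=\log\frac2{\zeta\delta},\quad \gamma=\frac1{300K^2L},\quad \kappa=\frac{\varepsilon}{12000K^2},\quad \rho=\frac{\kappa}{2KL}.$$
Note that $K\ge6$ and $L\ge10$.

The mechanism outputs one sample $\hat w$ from the distribution $\mu_S$ with density proportional to
$$f_S(w)=\exp\big(F(w)-8\kappa P(w)-\kappa\,\ell_S(w)-\|w\|\big).$$
This function is continuous. It is integrable because $F(w)\le J(I,s(w))$, which is bounded above.

**Theorem D.** The mechanism is $(\varepsilon,\delta)$-DP on datasets of size $n$. With probability at least $1-\beta$,
$$\ell_S(\hat w)\le\min_{\|w\|\le1}\ell_S(w)+O\Big(\frac{dK^4L\log(2n)+K^2\log(1/\beta)}{\varepsilon}\Big).$$

In our applications $\log U\le\operatorname{poly}(d)\log(2nX)$, so the error term is $O(\Delta)$.

## 4. The density on a trimmed ellipsoid

Fix $S$ and write $f=f_S$. For a cap $k\in[1,3K]$ and a point $w$, define the ellipsoid
$$B_k(w)=w+\xi k^{-1/\gamma}M_k(w)^{1/2}\,\mathbb B.$$
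When $k$ and $w$ are fixed, we abbreviate
$$B=B_k(w),\quad M=M_k(w),\quad \tau_j=t_j^k(w),\quad Q=\sum_j\tau_j^2,\quad R=\{j:\tau_j=k\},\quad m=|R|.$$
Thus $R$ is the set of trimmed records. The *trimmed distances* are
$$\sigma_j=\max\{s_j(w),\,k^{-1/\gamma}\|a_j\|_M\}.$$
Then $\tau_j=(\|a_j\|_M/\sigma_j)^\gamma$, so $M=M_\infty(\sigma)$. Put
$$F_0=F(\sigma)=J(M,\sigma),\qquad f_0=\exp\big(F_0-8\kappa Q-\kappa\ell_S(w)-\|w\|\big).$$

Parametrize $B$ by $u\in\mathbb B$. Then $y_j$ has gradient $c_j=\xi k^{-1/\gamma}M^{1/2}a_j$ in $u$. We have $\|c_j\|\le U$. We also have $\|c_j\|\le\xi\sigma_j$, with equality for $j\in R$. For $j\notin R$ we have $\sigma_j=s_j(w)$.

We write $\mathbb E_B$ and $\Pr_B$ for expectation and probability over a uniform point $v\in B$.

**Lemma 5.** Every $v\in B$ satisfies $\|v-w\|\le\xi$ and the following.

(a) $s_j(v)\le(1+\xi)\sigma_j$ for all $j$, and $s_j(v)\ge(1-\xi)\sigma_j$ for $j\notin R$.

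(b) $(1-\xi)^2M\preceq M_k(v)\preceq(1+\xi)^2M$.

(c) $t_j^k(v)\ge e^{-3\xi}\tau_j$ for all $j$. In particular, $t_j^k(v)\ge k-\frac12$ for $j\in R$.

(d) $|\ell_S(v)-\ell_S(w)|\le m+1$.

*Proof.* The distance bound follows from $M\preceq I$. Part (a) follows from $|y_j(v)-y_j(w)|\le\xi\sigma_j$.

For $N=(1+\xi)^2M$, part (a) gives $\min\{k,(\|a_j\|_N/s_j(v))^\gamma\}\ge\tau_j$. Hence
$$\Psi_{k,s(v)}(N)\succeq I+(1+\xi)^{-2}(M^{-1}-I)\succeq N^{-1}.$$
For $N=(1-\xi)^2M$ the same minimum is at most $\tau_j$. This follows from (a) if $j\notin R$ and from the cap if $j\in R$. Hence
$$\Psi_{k,s(v)}(N)\preceq I+(1-\xi)^{-2}(M^{-1}-I)\preceq N^{-1}.$$
Lemma 1 now gives (b). Part (c) follows from (a), (b) and $\frac{1+\xi}{1-\xi}\le e^{3\xi}$.

For (d), let $j\notin R$. If $|y_j(w)|\ge2$, the loss of record $j$ is the same at $v$ and $w$. Otherwise it changes by at most $2\xi\le1/n$. ∎

**Lemma 6.**

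(a) $\mathbb E_Bf\ge\frac12f_0\,e^{-2\kappa m-1}$.

(b) For every $v\in B$,
$$\frac{f(v)}{\mathbb E_Bf}\le2\exp\big(2+F(v)-F_0-8\kappa G_k(v)+3\kappa m\big).$$

(c) $\mathbb E_B\,e^{F(v)-F_0}\le\exp(2+2\rho kLm)$.

*Proof.* We use two numerical bounds: $(e^{6\xi}-1)Q\le12\xi\cdot9nK^2\le1$, and $(d+1)\xi+9\kappa\le1$.

(a) By Lemma 4(a), each $j\in R$ has $\Pr_B[s_j(v)<\zeta\sigma_j]\le d\zeta/\xi\le1/(2n)$. So on at least half of $B$ we have $s_j(v)\ge\zeta\sigma_j$ for all $j\in R$. Take such a point $v$.

By Lemmas 3 and 5, $M_\infty(v)\preceq(1+\xi)^2M$. Therefore $t_j(v)\le e^{3\xi}\tau_j$ for $j\notin R$, and $t_j(v)\le(2/\zeta)^\gamma k\le e^{\gamma L}k$ for $j\in R$. Since $k^2(e^{2\gamma L}-1)\le36K^2\gamma L\le\frac18$, we get
$$P(v)\le Q+1+m/8.$$
Lemmas 2 and 5(a) give $F(v)\ge F_0-\rho\sum_j\tau_j\log(1+\xi)\ge F_0-d\xi$. With Lemma 5(d), this yields $f(v)\ge f_0e^{-2\kappa m-1}$.

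(b) Lemmas 3 and 5(c) give $P(v)\ge Q-1+G_k(v)$. Hence
$$f(v)\le f_0\exp\big(F(v)-F_0-8\kappa G_k(v)+\kappa m+1\big).$$
Divide by the bound in (a).

(c) We bound $F(v)$ by $J(N,s(v))$ for the test matrix
$$N=(1-\xi)^2\Big(M^{-1}+\zeta^2k^{-2/\gamma}\sum_{j\in R}\frac{a_ja_j^\top}{s_j(v)^2}\Big)^{-1}.$$
We have $\operatorname{tr}N\le\operatorname{tr}M$. The quantity $(\|a_j\|_N/s_j(v))^\gamma$ is at most $\tau_j$ for $j\notin R$, by Lemma 5(a). For $j\in R$ it is at most $k\zeta^{-\gamma}\le k(1+2\gamma L)$. Comparing with $F_0=J(M,\sigma)$ term by term gives
$$F(v)-F_0\le-d\log(1-\xi)+2\rho kLm+\tfrac12\log\det\Big(I+\frac{\zeta^2}{\xi^2}\sum_{j\in R}\frac{c_jc_j^\top}{s_j(v)^2}\Big).$$
The first term is at most $1$. By Lemma 4(b), the exponential of the last term has mean at most $(1+d\Lambda\zeta/\xi)^n\le e$. ∎

The next lemma turns bounds on ellipsoids into bounds under $\mu_S$.

**Lemma 7.** Fix $k\in[1,3K]$ and a measurable set $Y$. If $\mathbb E_{B_k(w)}[f\mathbf 1_Y]\le p\,\mathbb E_{B_k(w)}f$ for every $w$, then $\mu_S(Y)\le2p$.

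*Proof.* Write $B_k(w)=w+D(w)$. For $g\ge0$, Tonelli's theorem gives
$$\int\mathbb E_{B_k(w)}g\,dw=\int g(v)\phi(v)\,dv,\qquad\text{where }\ \phi(v)=\int\frac{\mathbf 1[v\in B_k(w)]}{\operatorname{vol}D(w)}\,dw.$$

If $v\in B_k(w)$, Lemma 5(b) gives $w\in v+(1-\xi)^{-1}D(v)$ and $\operatorname{vol}D(w)\ge(1+\xi)^{-d}\operatorname{vol}D(v)$. Thus $\phi\le e^{3\xi d}$.

If $w\in v+(1-\xi)D(v)$, Lemma 5(b) with center $v$ gives $v\in B_k(w)$ and $\operatorname{vol}D(w)\le(1+\xi)^d\operatorname{vol}D(v)$. Thus $\phi\ge e^{-3\xi d}$.

Integrate the hypothesis over $w$ and use $e^{6\xi d}\le2$. ∎

## 5. No record is influential

For any record $(a_*,b_*)$, whether or not it belongs to $S$, define
$$t_*(w)=\big(\|a_*\|_{M_\infty(w)}/s_*(w)\big)^\gamma,$$
where $M_\infty$ is computed from $S$. For records of $S$ this is the weight defined earlier.

**Proposition 8.** Fix a dataset $S$ of at most $n$ records and any list of at most $n$ records. With probability at least $1-\delta/6$ over $w\sim\mu_S$, every listed record has $t_*(w)\le6K$.

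*Proof.* **Step 1: the total excess $E_K$ is at most $1/(8\rho)$.** For odd $k<K$, let
$$Y_k=\{v:\ E_K(v)>1/(8\rho),\ \ E_{k-1}(v)\le2E_{k+1}(v)\}.$$
These $K/2$ sets cover $\{E_K>1/(8\rho)\}$. Indeed, an uncovered point would have $E_0>2^{K/2}E_K>d/\rho$, contradicting (1).

Fix such a $k$ and any center $w$, and let $v\in Y_k\cap B$. Lemmas 5(c) and 3 give
$$m/2\le E_{k-1}(v)\le2E_{k+1}(v).$$
Since $x^2\ge4(x-1)$, we have
$$G_k(v)\ge4E_{k+1}(v)\ge\max\{m,\ 1/(2\rho)\}.$$
Therefore $8\kappa G_k(v)\ge4\kappa m+2\kappa/\rho=4\kappa m+4KL$. Also $2\rho kL\le\kappa$. So Lemma 6(b,c) gives
$$\frac{\mathbb E_B[f\mathbf 1_{Y_k}]}{\mathbb E_Bf}\le2e^{4-4KL}\le e^{-L}.$$
By Lemma 7, $\mu_S(Y_k)\le2e^{-L}$.

**Step 2: a single record.** Fix a listed record and let
$$Y=\{v:\ E_K(v)\le1/(8\rho),\ \ t_*(v)>6K\}.$$
Use the cap $k=3K$. Take any center $w$ such that $Y\cap B\ne\emptyset$, and let $v\in Y\cap B$. Lemmas 5(c) and 3 give $mK\le E_K(v)\le1/(8\rho)$. Hence
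$$3\kappa m\le\tfrac34L,\qquad \rho\sum_{j\in R}t_j(v)\le\rho\,(mK+E_K(v))\le\tfrac14.$$
Let $W(v)$ be the maximum of $1$ and the ratios $\sigma_j/s_j(v)$ for $j\in R$. By Lemmas 2 and 5(a), on $Y\cap B$ we have
$$F(v)-F_0\le\rho\sum_jt_j(v)\log\frac{\sigma_j}{s_j(v)}\le\tfrac14\log W(v)+1.$$
Lemma 4(a) gives $\Pr_B[W>x]\le nd/(\xi x)\le1/(\zeta x)$ for $x\ge1$. Integrating this tail bound gives $\mathbb E_BW^{1/2}\le2\zeta^{-1/2}$.

Next we bound the volume of $Y\cap B$. On this set, $t_*(v)>2k$ and $M_\infty(v)\preceq4M$. Therefore
$$|y_*(v)|\le s_*(v)\le2\cdot2^{-1/\gamma}\|c_*\|/\xi,\qquad\text{where } c_*=\xi k^{-1/\gamma}M^{1/2}a_*.$$
By Lemma 4(a), $\Pr_B[Y]\le2^{-1/\gamma}/\zeta$. Lemma 6(b) and Cauchy–Schwarz now give
$$\frac{\mathbb E_B[f\mathbf 1_Y]}{\mathbb E_Bf}\le2e^{3+3L/4}\big(2\cdot2^{-1/\gamma}\zeta^{-3/2}\big)^{1/2}\le3e^{3+3L/2}\,2^{-150K^2L}\le e^{-L}.$$
By Lemma 7, $\mu_S(Y)\le2e^{-L}$.

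The total failure probability is at most $(K+2n)e^{-L}=(K+2n)\zeta\delta/2\le\delta/6$. ∎

## 6. Proof of Theorem D

### Privacy

Let $S^+$ have $n$ records, and let $S$ be obtained by deleting one of them, which we index by $0$. A superscript $+$ marks quantities computed from $S^+$. At a point $w$, write $M$ and $M^+$ for the two untrimmed matrices. Define
$$\mathcal G=\{w:\ t_j^+(w)\le6K\text{ for all }j\in S^+\}.$$

**Lemma 9.** We have $M^+\preceq M$ everywhere. The set $\mathcal G$ has probability at least $1-\delta/6$ under both $\mu_S$ and $\mu_{S^+}$. On $\mathcal G$,
$$\log\frac{\det M}{\det M^+}\le0.3\,\varepsilon,\qquad\Big|\log\frac{f_{S^+}}{f_S}\Big|\le\frac\varepsilon4.$$

*Proof.* Let $\Psi$ and $\Psi^+$ be the untrimmed maps at $w$. Since $\Psi^+\succeq\Psi$, Lemma 1 gives $M^+\preceq M$. So $t_j^+\le t_j$ for all $j\in S^+$, where $t_0$ is defined as in Section 5. Proposition 8, with the list $S^+$, gives both probability bounds.

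Now let $w\in\mathcal G$. Then
$$\Psi(M^+)\succeq(1-\rho t_0^+)(M^+)^{-1}\succeq\tfrac12(M^+)^{-1}.$$
For $c=2^{2/\gamma}$ it follows that
$$\Psi(cM^+)=I+\tfrac2c\big(\Psi(M^+)-I\big)\succeq\tfrac2c\Psi(M^+)\succeq(cM^+)^{-1}.$$
Thus $M\preceq cM^+$, and $t_j\le2t_j^+\le12K$ for all $j\in S^+$.

Using $M$ as a test matrix for $F^+$ gives
$$F^+-F\le\rho t_0/\gamma\le1800K^2\kappa=0.15\,\varepsilon.$$
On the other hand, (1) gives
$$F^+-F=\tfrac12\log\frac{\det M}{\det M^+}+\Big(\frac1\gamma-\frac12\Big)(\operatorname{tr}M-\operatorname{tr}M^+).$$
Both terms are nonnegative, which proves the determinant bound.

Equation (1) also gives $\sum_{j\in S}(t_j-t_j^+)\le t_0^+\le6K$. Hence
$$0\le\sum_{j\in S}\big(t_j^2-(t_j^+)^2\big)\le18K\cdot6K.$$
As $(t_0^+)^2\le36K^2$, we get $|P^+-P|\le108K^2$. The loss changes by at most $1$. Altogether,
$$|\log(f_{S^+}/f_S)|\le(1800+864+1)K^2\kappa\le\varepsilon/4.\qquad∎$$

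**Lemma 10.** Suppose a mechanism has output density proportional to $g_S$ on datasets $S$ of size $n$ or $n-1$. Suppose that for every pair $S,S^+$ as above, $|\log(g_{S^+}/g_S)|\le\varepsilon/4$ on a set of probability at least $1-\delta/6$ under both output laws. Then the mechanism is $(\varepsilon,\delta)$-DP.

*Proof.* Put $p=\delta/6$. Call the set $\mathcal H$, the laws $\nu,\nu^+$, and the normalizing constants $Z,Z^+$. Then $(1-p)Z\le\int_{\mathcal H}g_S\le e^{\varepsilon/4}Z^+$. So every event $E$ satisfies $(1-p)\nu^+(E\cap\mathcal H)\le e^{\varepsilon/2}\nu(E)$, and hence
$$\nu^+(E)\le e^{\varepsilon/2}\nu(E)+2p.$$
The same holds with $\nu$ and $\nu^+$ exchanged. Replacing a record is a deletion followed by an insertion, and $2p(1+e^{\varepsilon/2})\le\delta$. ∎

Lemmas 9 and 10 prove privacy.

### Accuracy

Let $w^*$ minimize $\ell_S$ on $\mathbb B$. Apply Section 4 with center $w^*$ and cap $k=1$. By (1), $m\le d/\rho$ and $Q\le d/\rho$. Since $F_0\ge-\frac12\log\det M_1(w^*)$ and $\omega_d\ge d^{-d}$,
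$$e^{F_0}\operatorname{vol}B\ge\omega_d\,\xi^d\ge e^{-dL}.$$
Lemma 6(a) and $\kappa/\rho=2KL$ now give
$$\int f_S\ge\exp\big(-\kappa\ell_S(w^*)-20dKL-dL-3\big).\tag{2}$$

Next we bound the total mass of the base measure. Put $r=n^{1/\gamma}$ and use the test matrix $N=(I+r^2\sum_ja_ja_j^\top/s_j(w)^2)^{-1}$. Each term $(\|a_j\|_N/s_j(w))^\gamma$ is at most $1/n$, and $\rho/\gamma\le1$. Thus
$$F(w)\le d/2+1+\tfrac12\log\det N^{-1}.$$
By Lemma 4(b), the average of $e^F$ over any ball of radius $1$ is at most $e^{d/2+1}((n+1)rd\Lambda)^d$. Integrate over the centers of these balls. The norm differs from the norm of the center by at most $1$, and $\int e^{-\|w\|}dw=d!\,\omega_d\le(2d)^d$. Hence
$$\int e^{F(w)-\|w\|}\,dw\le\exp\big(O(dK^2L\log2n)\big).\tag{3}$$
Since $P\ge0$, (2) and (3) imply
$$\mu_S\{w:\ell_S(w)>\ell_S(w^*)+x\}\le\exp\big(-\kappa x+O(dK^2L\log2n)\big).$$
This completes the proof of Theorem D. ∎

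## 7. Linear constraints and halfspaces

Put $D_X=(d+1)!\,X^{d+1}$ and $\eta_X=1/(2(d+1)D_X)$. An *$X$-constraint* is an inequality $\langle a,x\rangle\ge b$ with all coefficients in $[\pm X]$.

**Lemma 11.** There is a data-independent map $\mathrm{Round}_X:\mathbb R^d\to\mathbb R^d$ such that $\mathrm{Round}_X(x)$ satisfies every $X$-constraint for which $\langle a,x\rangle\ge b-\eta_X$.

*Proof.* Let $Az\ge\mathbf b$ be the finite system of all such constraints. Suppose it is infeasible. Farkas' lemma gives $\lambda\ge0$ with $\lambda^\top A=0$ and $\lambda^\top\mathbf b=1$. A basic solution $\lambda$ has at most $d+1$ nonzero entries, each at most $D_X$ by Cramer's rule. Then
$$0=\lambda^\top Ax\ge1-(d+1)D_X\eta_X=\tfrac12,$$
a contradiction. Fix one solution for each feasible system of $X$-constraints, and let $\mathrm{Round}_X(x)$ be the one fixed for this system. ∎

**Proof of Theorem B.** By Cramer's rule applied to a minimal face, every feasible system of $X$-constraints has a solution of norm at most $dD_X$. Convert each input constraint into the record with
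$$y(w)=\big(\langle a,\,dD_Xw\rangle-b\big)/\eta_X,$$
and use the loss $\ell(y)=\min\{1,(-y)_+\}$. Then $\min_{\|w\|\le1}\ell_S(w)\le\mathrm{OPT}$, and we may take $\log U=O(d\log(2dX))$.

Apply Theorem D and output $\mathrm{Round}_X(dD_X\hat w)$. This is post-processing, so it preserves privacy. Every input constraint violated by the output has $y(\hat w)<-1$, and so contributes $1$ to $\ell_S(\hat w)$. ∎

**Proof of Theorem A.** Map an example $x$ with label $z\in\{\pm1\}$ to the constraint $z(\langle u,x\rangle-u_0)\ge1$ on $(u,u_0)\in\mathbb R^{d+1}$. If this constraint holds, the halfspace $\{x:\langle u,x\rangle\ge u_0\}$ classifies the example correctly. Conversely, every halfspace on the finite grid has a representation with $|\langle u,x\rangle-u_0|\ge1$ at all grid points.

So Theorem B privately returns a halfspace whose empirical error is within $O(\Delta/n)$ of the best possible. For the stated sample size, this excess is at most $\alpha/10$.

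We finish with the standard VC bounds [3], for VC dimension $d+1$. With $O((d\log(1/\alpha)+\log(1/\beta))/\alpha)$ realizable examples, every halfspace of empirical error at most $\alpha/10$ has true error at most $\alpha$. With $O((d+\log(1/\beta))/\alpha^2)$ arbitrary examples, all empirical errors are within $\alpha/4$ of the true errors. Each statement holds with probability at least $1-\beta$. Halving $\beta$ proves both claims. ∎

**Optimality.** For completeness, we include the standard proof that $n>d/(96\alpha\varepsilon)$ is necessary when $\delta\le\varepsilon$, $\alpha\le1/8$ and $\beta\le1/10$.

Give each standard basis vector mass $8\alpha/d$ and an independent uniform label. Put the remaining mass at the origin, with a fixed label. Every such labeling is realized by a halfspace. Changing one record moves the output law by at most $3\varepsilon$ in total variation. So flipping the label of one basis vector moves it by at most $24\alpha\varepsilon n/d$.

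If $n\le d/(96\alpha\varepsilon)$, each basis vector is therefore misclassified with probability at least $3/8$. The expected error on these points is then at least $3\alpha$. But the PAC guarantee bounds it by $\alpha+8\alpha\beta<2\alpha$.

## 8. A point in the convex hull

We prove Theorem C. The convex hull of any subset of $[\pm X]^d$ is an intersection of $X'$-constraints, for a public $X'$ with $\log X'\le\operatorname{poly}(d)\log(2X)$. This is the standard bound on facet complexity in terms of vertex complexity [21, Theorem 10.2], and it includes lower-dimensional hulls. Put
$$\Gamma=\frac{4ndXX'}{\eta_{X'}},\qquad \theta^2=8\log\frac{24(n+d+2)}{\beta\delta},\qquad \varepsilon_1=\frac{\varepsilon}{40\theta^2}.$$

**Algorithm.**

1. Map each input point $x_j$ to the record $a_j=\Gamma(1,x_j)\in\mathbb R^{d+1}$, $b_j=0$. Use the loss $\ell(y)=\min\{1,|y|\}$.
2. Draw $w\sim\mu_S$ in dimension $d+1$, with privacy parameters $(\varepsilon_1,\delta/2)$.
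3. Let $M=M_\infty(w)$ and $p_j=\rho\,t_j(w)/\|a_j\|_M$. Draw $g\sim\mathcal N(0,I)$ and set
$$V=(V_0,\dots,V_d)=\theta\sum_jp_ja_j+M^{-1/2}g.$$
4. Output $\mathrm{Round}_{X'}(\tilde x)$, where $\tilde x=(V_1,\dots,V_d)/V_0$. Almost surely $V_0\ne0$.

**Privacy.** We apply Lemma 10 to the pair $(w,V)$. Fix $S$, $S^+$ and $w\in\mathcal G$, and put $A=M^{1/2}(M^+)^{-1}M^{1/2}$. By Lemma 9,
$$A\succeq I,\qquad \operatorname{tr}(A-I)\le\det A-1\le\varepsilon_1.$$
Change variables to $x=M^{1/2}(V-\theta\sum_{j\in S}p_ja_j)$. The two conditional laws given $w$ become $\mathcal N(0,I)$ and $\mathcal N(h,A)$, for some vector $h$.

For $j\in S$ we have $p_jM^{1/2}a_j=\rho t_je_j$ and
$$1\le p_j^+/p_j=(e_j^\top A^{-1}e_j)^{-(1-\gamma)/2}\le e_j^\top Ae_j.$$
Using (1), we obtain
$$\|h\|/\theta\le\rho\sum_{j\in S}t_j\,e_j^\top(A-I)e_j+\rho t_0^+\|A\|^{1/2}\le\operatorname{tr}(A-I)+12K\rho\le2\varepsilon_1.$$

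The logarithm of the ratio of the two Gaussian densities at $x$ is
$$-\tfrac12\log\det A+\tfrac12x^\top(I-A^{-1})x+h^\top A^{-1}x-\tfrac12h^\top A^{-1}h.$$
Consider the components of $x$ along an orthonormal eigenbasis of $A$ and along the direction of $A^{-1}h$. Under either law, each has mean at most $\theta$ in absolute value and variance at most $2$. So all of them are at most $2\theta$ in absolute value, except with probability $2(d+2)e^{-\theta^2/4}\le\delta/12$. In that case the log-ratio is at most $9\theta^2\varepsilon_1$ in absolute value.

Together with Lemma 9, the unnormalized joint densities of $(w,V)$ have log-ratio at most $10\theta^2\varepsilon_1=\varepsilon/4$ in absolute value. This holds on a set of probability at least $1-\delta/6$ under both laws. Lemma 10 and post-processing give privacy.

**Accuracy.** We have $\ell_S(0)=0$. By Theorem D, with probability at least $1-\beta/2$, only $O(\Delta\theta^2)$ records have $s_j(w)>1$. By (1), at most $(d+1)/\rho=O(\Delta\theta^2)$ records have $t_j>1$. For a large enough constant $C$, $n$ exceeds the sum of these two bounds. So some record has $s_j=1$ and $t_j\le1$. For this record, $p_j=\rho\,t_j^{1-1/\gamma}\ge\rho$.

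The defining equation of $M$ gives
$$M^{-1/2}g=M^{-1}M^{1/2}g=M^{1/2}g+\sum_jp_j\langle e_j,g\rangle a_j.$$
Therefore
$$V=\sum_jq_ja_j+M^{1/2}g,\qquad\text{where } q_j=p_j(\theta+\langle e_j,g\rangle).$$
With probability at least $1-\beta/2$, all the $\langle e_j,g\rangle$ and all coordinates of $g$ are at most $\theta/2$ in absolute value. Then every $q_j$ is nonnegative, and $q=\sum_jq_j\ge\theta\rho/2$.

Hence $\bar x=\sum_jq_jx_j/q$ lies in the convex hull. Since $M\preceq I$,
$$\Big\|\frac V{\Gamma q}-(1,\bar x)\Big\|\le\frac{\sqrt{d+1}}{\Gamma\rho}\le\frac n\Gamma.$$
It follows that $\|\tilde x-\bar x\|_\infty\le4Xn/\Gamma=\eta_{X'}/(dX')$. So $\tilde x$ satisfies every $X'$-constraint defining the hull up to slack $\eta_{X'}$. By Lemma 11, the output lies in the hull. ∎
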